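\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ex}{Ex}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}[lem]{Proposition}
\newtheorem{corollary}[lem]{Corollary}
\newtheorem{theorem}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{construction}[lem]{Construction}
\newtheorem{example}[lem]{Example}
\newtheorem{remark}[lem]{Remark}
\newtheorem{notation}[lem]{Notation}

\title[Finiteness of toric Calabi--Yau complete intersections]
{Finiteness of Calabi--Yau complete intersections\\ in toric varieties}
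\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Calabi--Yau complete intersections of a given dimension
in Gorenstein toric Fano varieties form a bounded family, although their
codimension is unbounded. In terms of polytopes, the nef partitions of all
reflexive polytopes together produce only finitely many deformation
families of Calabi--Yau manifolds in each dimension. The proof also covers
non-toric Fano varieties. Up to birational equivalence, it bounds all
general complete intersections of Kodaira dimension zero in algebraic
tori, with no condition on the Newton polytopes.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{nef partition} is a Minkowski decomposition
$\Delta=\Delta_1+\dots+\Delta_r$ of a reflexive polytope into lattice
polytopes containing the origin. It splits the anticanonical class of the
Gorenstein toric Fano variety of $\Delta$ into $r$ base point free
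summands, whose general members intersect in a Calabi--Yau variety of
dimension $n=\dim\Delta-r$. This construction is due to Batyrev~\cite{B}
for $r=1$ and to Borisov~\cite{Bo} in general. There are finitely many
reflexive polytopes in each dimension~\cite{LZ}. Kreuzer and
Skarke~\cite{KS} listed those of dimension four, Sch\"oller and
Skarke~\cite{SS} found the weight systems in dimension five, and
Ghirlanda~\cite{G} classified the reflexive simplices in dimensions five
and six.

All these lists fix the dimension of the polytope. If one fixes the
dimension $n$ of the Calabi--Yau variety instead, then infinitely many
polytopes contribute, because $r$ is not bounded in terms of $n$. So it is
not clear that new Calabi--Yau families ever stop appearing. Finiteness is
known for complete intersections in products of projective spaces, by
Green and H\"ubsch~\cite{GH}, and for quasismooth complete intersections
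in weighted projective spaces, by Chen~\cite{Ch}. Batyrev and
Nill~\cite[Sec.~4]{BN} asked, in the wider setting of Gorenstein
polytopes, whether only finitely many stringy $E$-functions occur for
each $n$, up to scalar multiples. To our knowledge, finiteness of the
number of families was not known for any $n\geq 3$.

Our first result proves it for all $n$, and the ambient variety need not
be toric. We work over $\C$. A \emph{Calabi--Yau variety} is a normal
projective variety with canonical singularities and $K\sim_\Q 0$. A set of
projective varieties is \emph{bounded} if all its members occur as fibres
of one projective morphism between schemes of finite type.

\begin{theorem}\label{thm:main}
For every $n\geq1$ there is a bounded set $\cF_n$ of $n$-dimensional
Calabi--Yau varieties with the following property. Let $r\geq 1$ be
arbitrary and let $Y$ be a projective variety of dimension $n+r$ with
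canonical singularities such that
\[
-K_Y\ \sim\ D_1+\dots+D_r
\]
is big, where the $D_i$ are general members of base point free linear
systems of Cartier divisors. Then $\cF_n$ contains every connected
component $X$ of $D_1\cap\dots\cap D_r$. It also contains every normal
projective variety with a crepant birational morphism to $X$.
\end{theorem}

For toric $Y$ we obtain the following.

\begin{corollary}\label{cor:toric}
Fix $n\geq 1$. Consider all decompositions
$\Delta=\Delta_1+\dots+\Delta_r$ of reflexive polytopes of dimension $n+r$
into lattice polytopes, with $r$ arbitrary, and the associated general
complete intersections.
\begin{enumerate}
\item The projective crepant resolutions of their connected components
fall into finitely many deformation classes. In particular, they have
finitely many diffeomorphism types and Hodge diamonds.
\item Up to integer multiples, the complete intersections have finitely
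many stringy $E$-functions.
\item If the complete intersection is connected, then all mixed volumes
of the tuples
$(\Delta_1,\dots,\Delta_r,\Delta_{i_1},\dots,\Delta_{i_n})$ are bounded
by a constant depending only on $n$.
\end{enumerate}
\end{corollary}

By the formula of Batyrev and Borisov~\cite{BB}, assertion~(2) answers the
question of~\cite{BN} for all Gorenstein polytopes that come from complete
intersections. If we only ask for birational models, then reflexivity can
be dropped altogether.

\begin{theorem}\label{thm:tori}
Let $n\geq 1$ and $r\geq0$, and let $\cA_1,\dots,\cA_r\subseteq\Z^{n+r}$
be arbitrary non-empty finite sets. For each $i$, let $f_i$ be a general
Laurent polynomial with support $\cA_i$. Then every irreducible component
of Kodaira dimension zero of
\[
\{f_1=\dots=f_r=0\}\ \subseteq\ (\C^*)^{n+r}
\]
is birational to a member of $\cF_n$.
\end{theorem}

The anticanonical degree of $X$ is unbounded, see Example~\ref{ex:chain},
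so one has to find a better polarization. We select at most $n$ of the
equations whose sum is already big on $X$, and we regard all the other
equations as defining a new ambient variety. Proposition~\ref{prop:ambient}
shows that this ambient variety is weak Fano of dimension at most $2n$.
Birkar's boundedness theorems~\cite{Bi2,Bi3} then apply, and they are the
deep input of the proof. The special case where a single equation is
ample, so that $X$ is an anticanonical divisor in the intersection of the
others, is a classical observation.

We do not treat Gorenstein polytopes that do not come from complete
intersections, so that part of the question in~\cite{BN} is not settled
here. Our bounds are not explicit.

\tableofcontents

\section{Models of complete intersections}\label{sec:models}

In this section we show that a certain expression for the adjoint divisor
is inherited by general complete intersections. Working on a smooth
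variety allows us to treat Cartier and non-Cartier equations at once.

\begin{notation}\label{not:system}
A \emph{system} on a smooth projective variety $W$ is a tuple
$\Lambda=(\Lambda_1,\dots,\Lambda_r)$ of base point free linear systems,
where $r\geq0$. Given members $M_i\in\Lambda_i$ and a subset $J$ of
$[r]\coloneqq\{1,\dots,r\}$, we set
\[
M_J\coloneqq\sum_{j\in J}M_j,\qquad
V_J\coloneqq\bigcap_{j\in J}M_j,\qquad
M\coloneqq M_{[r]},\qquad V\coloneqq V_{[r]},
\]
with $V_\varnothing=W$. The word \emph{general} refers to a dense open
subset of $\Lambda_1\times\dots\times\Lambda_r$.
\end{notation}

\begin{remark}\label{rmk:general}
Consider the incidence variety
\[
\cV_J\coloneqq\{(x,M_1,\dots,M_r);\ x\in V_J\}
\ \subseteq\ W\times\Lambda_1\times\dots\times\Lambda_r .
\]
If non-empty, it is a bundle over $W$ whose fibres are products of
projective spaces. Hence it is smooth and irreducible. Generic smoothness
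and a dimension count give the following for general $M_i$. The scheme
$V_J$ is empty or smooth of pure codimension $|J|$. No component of $V_J$
lies in a proper closed subset of $W$, or of $\cV_J$, that was fixed in
advance. Moreover, the components of the general $V_J$ are parametrized by
an irreducible variety, by Stein factorization.
\end{remark}

\begin{definition}\label{def:model}
A \emph{model} of a system $\Lambda$ on $W$ is a pair $(p,A)$, where
$p\colon W\to Y$ is a birational morphism onto a normal projective variety
and $A$ is a $\Q$-Cartier $\Q$-divisor on $Y$, such that
\[
K_W+M\ \sim_\Q\ p^*A+E
\]
for an effective $p$-exceptional $\Q$-divisor $E$.
\end{definition}

We denote by $\Ex(p)\subseteq W$ the locus where $p$ is not a local
isomorphism. For a smooth subvariety $Z\subseteq W$ not contained in
$\Ex(p)$, we write $Z'$ for the normalization of $p(Z)$ and
$p_Z\colon Z\to Z'$ for the induced birational morphism. The pullback of
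$A$ to $Z'$ is denoted by $A_Z$.

\begin{proposition}\label{prop:restrict}
Let $(p,A)$ be a model of $\Lambda$, let the $M_i$ be general, and let $Z$
be a component of $V_J$. Then $(p_Z,A_Z)$ is a model of the system
$(\Lambda_i|_Z)_{i\notin J}$. If $J=[r]$, then $Z'$ has canonical
singularities and $K_{Z'}\sim_\Q A_Z$.
\end{proposition}

The proof closes this section. It uses the \emph{different}. Let $S$ be a
prime divisor on a normal variety $Y$. Let $\Theta$ be a $\Q$-divisor
whose support does not contain $S$, such that $K_Y+S+\Theta$ is
$\Q$-Cartier. The different $\Diff(\Theta)$ is a $\Q$-divisor on the
normalization of $S$ with the following properties,
see~\cite[4.5 and 4.7]{K}.
\begin{enumerate}
\item[(D1)] If $\Theta$ is effective, then so is $\Diff(\Theta)$.
\item[(D2)] Let $p\colon W\to Y$ be a resolution such that the strict
transform $Z$ of $S$ is smooth, and write
$K_W+Z+\Theta_W=p^*(K_Y+S+\Theta)$. Then
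$\Diff(\Theta)=(p_Z)_*(\Theta_W|_Z)$.
\end{enumerate}

\begin{lem}\label{lem:onestep}
Let $(p,A)$ be a model of $\Lambda$. Let $M_1\in\Lambda_1$ be smooth, and
let $Z$ be a component of $M_1$ not contained in $\Ex(p)$. Then
$(p_Z,A_Z)$ is a model of $(\Lambda_2|_Z,\dots,\Lambda_r|_Z)$.
\end{lem}

\begin{proof}
Let $E$ be as in Definition~\ref{def:model}. Since the $\Lambda_i$ are
base point free, we can choose $M_2,\dots,M_r$ containing neither $Z$ nor
any component of $E|_Z$. Set $R\coloneqq(M_2+\dots+M_r)|_Z$. The other
components of $M_1$ are disjoint from $Z$, so adjunction gives
\[
K_Z+R\ \sim_\Q\ p_Z^*A_Z+E|_Z .
\]
The divisor $E|_Z$ is effective. It remains to show that it is
$p_Z$-exceptional.

Set $S\coloneqq p(Z)$ and $\Theta\coloneqq p_*(M-Z)$. Then $\Theta$ is
effective, its support does not contain $S$, and
$K_Y+S+\Theta\sim_\Q A$ is $\Q$-Cartier. We have
\[
K_W+M-E\ =\ p^*(K_Y+S+\Theta),
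\]
because the difference of the two sides is $p$-exceptional and
$\Q$-linearly trivial. By~(D2),
\[
\Diff(\Theta)\ =\ (p_Z)_*R-(p_Z)_*(E|_Z).
\]
The left hand side is effective by~(D1). The two effective divisors on the
right have no common component. Hence $(p_Z)_*(E|_Z)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:restrict}]
Intersecting with the $M_j$, $j\in J$, one at a time, we obtain a chain of
smooth varieties $W=Z_0\supset Z_1\supset\dots\supset Z_{|J|}=Z$. By
Remark~\ref{rmk:general}, none of them lies in $\Ex(p)$. The morphism
$p_{Z_k}$ is a local isomorphism outside $\Ex(p)$, so $Z_{k+1}$ does not
lie in $\Ex(p_{Z_k})$. Thus Lemma~\ref{lem:onestep} applies at each step,
which proves the first assertion.

If $J=[r]$, we obtain $K_Z\sim_\Q p_Z^*A_Z+E_Z$ with $E_Z$ effective and
$p_Z$-exceptional. Pushing forward shows that $K_{Z'}\sim_\Q A_Z$ is
$\Q$-Cartier. Then $K_Z=p_Z^*K_{Z'}+E_Z$, so $Z'$ is canonical.
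\end{proof}

\section{Ambient varieties of bounded dimension}\label{sec:ambient}

Here we prove Theorem~\ref{thm:main}, Corollary~\ref{cor:toric}, and the
following birational statement, which we need in Section~\ref{sec:tori}.
We write $\kappa$ for the Iitaka dimension of a divisor and for the
Kodaira dimension of a variety.

\begin{theorem}\label{thm:birational}
Let $\Lambda=(\Lambda_1,\dots,\Lambda_r)$ be a system on a smooth
projective variety $W$ of dimension $n+r$, where $n\geq1$. Assume that $M$
is big and $\kappa(K_W+M)=0$. Then, for general $M_i$, every component of
$V$ is birational to a member of $\cF_n$.
\end{theorem}

We first recall the two results of Birkar and define $\cF_n$. A
\emph{canonical weak Fano variety} is a projective variety $Z$ with
canonical singularities such that $-K_Z$ is nef and big.

\begin{theorem}[Birkar]\label{thm:birkar}
\leavevmode
\begin{enumerate}
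\item For every $N$ there are positive integers $m(N)$ and $v(N)$ such
that, for every canonical weak Fano variety $Z$ of dimension at most $N$,
the divisor $m(N)K_Z$ is Cartier and $(-K_Z)^{\dim Z}\leq v(N)$.
\item For fixed $n$ and $c$, the $n$-dimensional Calabi--Yau varieties
having a nef and big Cartier divisor $L$ with $L^n\leq c$ form a bounded
set.
\end{enumerate}
\end{theorem}

Assertion~(1) follows from the boundedness of these
varieties~\cite[Thm.~1.1]{Bi2} together with~\cite[Lemma~2.24]{Bi1}.
Assertion~(2) is a special case of~\cite[Cor.~1.6]{Bi3}.

\begin{construction}\label{constr:family}
Let $\cF_n$ be the set of all $n$-dimensional Calabi--Yau varieties having
a nef and big Cartier divisor $L$ with
\[
L^n\ \leq\ m(2n)^n\,v(2n).
\]
This set is bounded by Theorem~\ref{thm:birkar}~(2). If $X\in\cF_n$ and
$\widetilde X\to X$ is a crepant birational morphism from a normal
projective variety, then pulling back $L$ shows $\widetilde X\in\cF_n$.
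\end{construction}

The next lemma selects the equations that we keep.

\begin{lem}\label{lem:select}
Let $\Lambda$ be a system with $M$ big, let the $M_i$ be general, and let
$X$ be a component of $V$ of dimension $n\geq1$. Then there is a subset
$I\subseteq[r]$ with $|I|\leq n$ and $M_I^n\cdot X>0$.
\end{lem}

\begin{proof}
The morphism given by $|M|$ is quasi-finite on a dense open subset of $W$.
This subset meets $X$ by Remark~\ref{rmk:general}. Hence
\[
0\ <\ M^n\cdot X\ =\ \sum_{i_1,\dots,i_n}M_{i_1}\cdots M_{i_n}\cdot X .
\]
Choose a positive summand and set $I\coloneqq\{i_1,\dots,i_n\}$. Since all
$M_i$ are nef, $M_I^n\cdot X$ is at least this summand.
\end{proof}

\begin{proposition}\label{prop:ambient}
Let $(p,0)$ be a model of $\Lambda$, let the $M_i$ be general, and let $X$
be a component of $V$ of dimension $n\geq1$. Let $I\subseteq[r]$ be such
that $M_I^n\cdot X>0$ and $D\coloneqq p_*M_I$ is $\Q$-Cartier and nef.
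Denote by $Z$ the component of $V_{[r]\setminus I}$ containing $X$.
\begin{enumerate}
\item $Z'$ is a canonical weak Fano variety of dimension $n+|I|$, and
$-K_{Z'}\sim_\Q D_Z$.
\item $X'$ is a Calabi--Yau variety, and
$0<M_I^n\cdot X\leq D_X^n\leq(-K_{Z'})^{n+|I|}$.
\item If $|I|\leq n$, then $X'\in\cF_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $K_W+M\sim_\Q E$ with $E$ effective and $p$-exceptional, and set
$H\coloneqq p^*D$. The divisor $M_I$ has no $p$-exceptional component, so
it is the strict transform of $D$. Thus $H=M_I+G$ with $G$ effective and
$p$-exceptional. It follows that
\[
K_W+M_{[r]\setminus I}\ \sim_\Q\ p^*(-D)+(E+G).
\]
This says that $(p,-D)$ is a model of the system
$(\Lambda_j)_{j\notin I}$. By Proposition~\ref{prop:restrict}, the variety
$Z'$ is canonical and $-K_{Z'}\sim_\Q D_Z$ is nef. Applying the same
proposition to the model $(p,0)$ of $\Lambda$, we see that $X'$ is
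Calabi--Yau.

For $i\in I$, the divisor $H-M_i=G+M_{I\setminus\{i\}}$ is effective, and
its support does not contain $Z$. So, in a product of nef divisors on $Z$,
replacing a factor $M_i$ by $H$ does not decrease the intersection number.
Likewise, $H-M_I=G$ restricts to an effective divisor on $X$. Since $X$ is
one of the components of $Z\cap V_I$, we obtain
\[
H^{n+|I|}\cdot Z
\ \geq\ H^n\cdot\prod_{i\in I}M_i\cdot Z
\ \geq\ H^n\cdot X
\ \geq\ M_I^n\cdot X\ >\ 0 .
\]
The first term equals $(-K_{Z'})^{n+|I|}$ and the third equals $D_X^n$. In
particular, $-K_{Z'}$ is big. This proves (1) and~(2).

The variety $p(Z)$ is smooth at the generic point of $p(X)$, so $X'\to Y$
lifts to a morphism $X'\to Z'$. If $|I|\leq n$, then $\dim Z'\leq2n$. By
Theorem~\ref{thm:birkar}~(1), the pullback $L$ of $-m(2n)K_{Z'}$ to $X'$
is Cartier. As $L\sim_\Q m(2n)D_X$, assertion~(2) shows that $L$ is nef
and big with $L^n\leq m(2n)^nv(2n)$.
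\end{proof}

\begin{example}\label{ex:chain}
Let $k\geq1$ and $Y=\Pp^n\times(\Pp^1)^{k+1}$, with hyperplane classes
$h,t_0,\dots,t_k$. Consider
\[
D_0\sim(n+1)h+t_0+t_k,\qquad D_j\sim t_{j-1}+t_j,\quad j=1,\dots,k.
\]
These classes sum up to $-K_Y$. Each $D_j$ with $j\geq1$ identifies two
consecutive factors $\Pp^1$. Hence
$Z=D_1\cap\dots\cap D_k\cong\Pp^n\times\Pp^1$, and $X=D_0\cap Z$ has
bidegree $(n+1,2)$. The anticanonical degree
\[
(-K_Y)^n\cdot X\ =\ (n+1)^n\bigl(2+2n(k+1)\bigr)
\]
is unbounded in $k$, whereas the choice $I=\{0\}$ gives a polarization
independent of $k$. At the other extreme, for the product of $n$ plane
cubics in $(\Pp^2)^n$ the set $I$ must contain all $n$ equations.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p\colon W\to Y$ be a resolution, and let $\Lambda_i$ be the pullback
of the $i$-th linear system. Then $M\sim-p^*K_Y$ is big. Since $Y$ is
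canonical, $(p,0)$ is a model of $\Lambda$. For every $I\subseteq[r]$, the
divisor $p_*M_I=\sum_{i\in I}D_i$ is Cartier and nef. By Bertini's
theorem, $D_1\cap\dots\cap D_r$ is normal. So each of its connected
components is the variety $X'$ associated with a component of $V$. It
belongs to $\cF_n$ by Lemma~\ref{lem:select} and
Proposition~\ref{prop:ambient}. The assertion on crepant morphisms was
noted in Construction~\ref{constr:family}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:toric}]
The toric variety $Y$ of $\Delta$ is Fano with canonical singularities.
The $\Delta_i$ define base point free Cartier divisors $D_i$ whose sum is
anticanonical. Thus Theorem~\ref{thm:main} applies.

The smooth members of a bounded set occur in finitely many smooth
projective families with connected base. This gives~(1).

The stringy $E$-function of a variety is determined by the discrepancies
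of a log resolution and the Hodge numbers of the strata of its exceptional
divisor~\cite{B2}. After stratifying the base and passing to \'etale
covers, the members of $\cF_n$ are fibres of finitely many families with
connected base that have a simultaneous log resolution, with exceptional
prime divisors $E_k$. The Hodge numbers of the strata are constant in each
family. For a Calabi--Yau fibre, the discrepancies are the unique numbers
$a_k$ with $[K]=\sum a_k[E_k]$ in the rational cohomology of the
resolution, so they are constant as well. Hence the members of $\cF_n$
have finitely many stringy $E$-functions. The components of a general
complete intersection are general members of one irreducible family, by
Remark~\ref{rmk:general}. By the same argument they have equal stringy
$E$-functions. This gives~(2).

The normalized mixed volume in~(3) equals $D_{i_1}\cdots D_{i_n}\cdot X$.
If it is positive, we apply Proposition~\ref{prop:ambient} with
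$I=\{i_1,\dots,i_n\}$ and find that it is at most $v(2n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:birational}]
We use the following result of~\cite[Thm.~1.2 and Cor.~3.9.2]{BCHM}. A
$\Q$-factorial projective klt pair with big boundary and pseudo-effective
log canonical divisor has a $\Q$-factorial minimal model, on which the log
canonical divisor is semiample.

Let $\Theta$ be one half of a general member of $|2M|$, and let
$(Y,\Theta_Y)$ be a minimal model of $(W,\Theta)$. Since
$\kappa(K_W+M)=0$, we have $K_Y+\Theta_Y\sim_\Q0$. For $I\subseteq[r]$,
let $D_I$ be the pushforward of $M_I$ to $Y$. For small rational
$\varepsilon>0$, the pair $(Y,\Theta_Y+\varepsilon D_I)$ is klt with big
boundary, and its log canonical divisor is $\Q$-linearly equivalent to
$\varepsilon D_I$. A minimal model of this pair is a birational
contraction $Y\dashrightarrow Y_I$ such that the pushforward of $D_I$ is
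$\Q$-Cartier and nef.

Replace $W$ by a smooth birational model that dominates $W$, $Y$ and all
the $Y_I$, and pull back $\Lambda$. This does not change the birational
classes of the components of the general $V$. We now have
$K_W+M\sim_\Q E$, where $E$ is effective and exceptional over $Y$. Since
$Y\dashrightarrow Y_I$ extracts no divisor, $E$ is exceptional over each
$Y_I$. So each morphism $p_I\colon W\to Y_I$ gives a model $(p_I,0)$ of
$\Lambda$.

Choose the $M_i$ general with respect to these finitely many models. Given
a component $X$ of $V$, choose $I$ by Lemma~\ref{lem:select}. Then
Proposition~\ref{prop:ambient}, applied to $(p_I,0)$, shows that $X$ is
birational to a member of $\cF_n$.
\end{proof}

\section{Complete intersections in tori}\label{sec:tori}

This section derives Theorem~\ref{thm:tori} from
Theorem~\ref{thm:birational}. We have to pass from the hypothesis
$\kappa(X)=0$ to the hypothesis $\kappa(K_W+M)=0$. The following example
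shows that this step needs an assumption on $W$.

\begin{example}
Let $X$ be any Calabi--Yau manifold with a very ample divisor $H$, and let
$W=\Pp(\cO_X\oplus\cO_X(H))$. The tautological system on $W$ is base point
free and big, and its general member is isomorphic to $X$. Already for K3
surfaces, these varieties are not birationally bounded.
\end{example}

For toric $W$ we will show that either $\kappa(K_W+M)=0$, or some
equations can be eliminated together with the same number of variables.
Our use of the toric minimal model program follows the work of
Ishii~\cite{I} on hypersurfaces; see also Batyrev~\cite{B3}. The first
lemma describes the fibres of a Mori fibre space.

\begin{lem}\label{lem:fano}
Let $\Lambda$ be a system on $W$ with $\dim\Lambda_i\geq1$ for all $i$.
Let $(p,A)$ be a model such that $-A$ is ample and the divisor $E$ of
Definition~\ref{def:model} has simple normal crossing support. Then the
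general $V$ is non-empty and irreducible. It is either a point, or it
satisfies $\kappa(V)=-\infty$.
\end{lem}

\begin{proof}
For every $J\subseteq[r]$ we have
\[
\lceil E\rceil-M_J\ \sim_\Q\
K_W+(\lceil E\rceil-E)+\bigl(M_{[r]\setminus J}-p^*A\bigr),
\]
and the last summand is nef and big. By Kawamata--Viehweg vanishing,
$\cO_W(\lceil E\rceil-M_J)$ has no higher cohomology. Since $E$ is
exceptional, $h^0(W,\lceil E\rceil)=1$. For $J\neq\varnothing$ we have
$h^0(W,M_J)\geq2$, and therefore $h^0(W,\lceil E\rceil-M_J)=0$.

The scheme $V$ is empty or of codimension $r$. In both cases the Koszul
complex of $M_1,\dots,M_r$ resolves $\cO_V$. Twisting it by
$\lceil E\rceil$ and taking cohomology, we obtain
\[
H^0(V,\lceil E\rceil|_V)\ \cong\ H^0(W,\lceil E\rceil)\ =\ \C .
\]
So $V$ is non-empty. Each component of the smooth scheme $V$ contributes a
non-zero section, as it does not lie in the support of $E$. Hence $V$ is
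irreducible.

By Proposition~\ref{prop:restrict}, the variety $V'$ is canonical and
$-K_{V'}$ is ample. If $\dim V>0$, this gives $\kappa(V)=-\infty$.
\end{proof}

\begin{notation}
Let $\cA_i$ and $f_i$ be as in Theorem~\ref{thm:tori}, and set
$T\coloneqq(\C^*)^{n+r}$. Let $\Delta_i$ be the convex hull of $\cA_i$,
and let $\Delta_J\coloneqq\sum_{j\in J}\Delta_j$. Choose a smooth
projective toric compactification $W$ of $T$ whose fan refines the normal
fans of all $\Delta_i$. The monomials of $\cA_i$ span a base point free
linear system $\Lambda_i$ on $W$. By Remark~\ref{rmk:general}, the zero
set of general $f_1,\dots,f_r$ in $T$ is dense in $V$.
\end{notation}

\begin{remark}\label{rmk:fibres}
Let $T=T'\times T''$ be a splitting into subtori. Let $J\subseteq[r]$ be
such that the $f_j$ with $j\in J$ are functions on $T'$ up to monomial
factors, and let $U\subseteq T'$ be their common zero set. For each
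$t\in T'$, restriction to $\{t\}\times T''$ maps the polynomials supported
in $\cA_i$ linearly \emph{onto} the polynomials supported in the
projection of $\cA_i$. Now apply Remark~\ref{rmk:general} to $\cV_J$. It
shows that, for general $f_1,\dots,f_r$ and a general point $t$ of any
component of $U$, the restrictions of the $f_i$, $i\notin J$, to
$\{t\}\times T''$ are general polynomials with the projected supports.
\end{remark}

We also use the following consequence of the theorems of Bernstein and
Minkowski, see~\cite{Kh}. General Laurent polynomials with Newton
polytopes $\Delta_1,\dots,\Delta_k$ have a common zero in the torus if and
only if $\dim\Delta_J\geq|J|$ for all $J\subseteq[k]$.

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
We fix $n$ and use induction on $r$. Let $X$ be a component of $V$ with
$\kappa(X)=0$. If $\dim\Delta_{[r]}<n+r$, then $X$ is birational to a
product with $\C^*$, which is impossible. This covers the case $r=0$, and
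it shows that $M$ is big.

Suppose that $\dim\Delta_J\leq|J|$ for some non-empty $J\subseteq[r]$.
Since $V$ is non-empty, equality holds. Then the $f_j$ with $j\in J$ are,
up to monomials, functions on a factor $T'$ of dimension $|J|$, where they
have finitely many common zeros. By Remark~\ref{rmk:fibres}, the variety
$X\cap T$ is a component of the zero set of $r-|J|$ general polynomials in
a torus of dimension $n+r-|J|$. The induction hypothesis applies. So we
may assume that
\begin{equation}\label{eq:irreducible}
\dim\Delta_J\ \geq\ |J|+1\qquad
\text{for all non-empty } J\subseteq[r].
\end{equation}

\smallskip
\emph{Case 1: $K_W+M$ is pseudo-effective.}
As $W$ is toric, $\kappa(K_W+M)\geq0$. Assume that $\kappa(K_W+M)>0$. Then
some multiple of $K_W+M$ has two monomial sections whose quotient is a
non-trivial character $\chi$. By~\eqref{eq:irreducible} and the criterion
above, the polynomials $f_1,\dots,f_r,\chi-c$ have a common zero for
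general $c\in\C$. So $\chi$ is non-constant on some component of the
general $V$. By Remark~\ref{rmk:general}, it is then non-constant on every
component. Since $(K_W+M)|_X\sim K_X$, the two sections restrict to
linearly independent pluricanonical forms on $X$. This contradicts
$\kappa(X)=0$. Hence $\kappa(K_W+M)=0$, and
Theorem~\ref{thm:birational} applies.

\smallskip
\emph{Case 2: $K_W+M$ is not pseudo-effective.}
Run the toric minimal model program for $K_W+M$,
see~\cite[Ch.~15]{CLS}. It ends with a toric variety $Y$ and a toric
fibration $Y\to B$ with $\dim B<\dim Y$. The pushforward $A$ of $K_W+M$ to
$Y$ is $\Q$-Cartier, and $-A$ is ample over $B$. After replacing $W$ by a
smooth projective toric variety dominating both $W$ and $Y$, we have a
model $(p\colon W\to Y,A)$ whose divisor $E$ is torus invariant.

The fibration gives a splitting $T=T'\times T''$, where $T'$ is the torus
of $B$ and $\dim T''\geq1$. Over $T'$, the morphism $p$ is the product of
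$T'$ with a toric birational morphism $W''\to Y''$ between
compactifications of $T''$. Let $J$ be the set of all $j$ such that $f_j$
is a function on $T'$ up to a monomial factor. For $j\in J$, the system
$\Lambda_j|_{W''}$ is trivial. For $i\notin J$, the system
$\Lambda_i|_{W''}$ has positive dimension. So the system
$(\Lambda_i|_{W''})_{i\notin J}$ and the restricted model satisfy the
assumptions of Lemma~\ref{lem:fano}.

Let $U\subseteq T'$ be as in Remark~\ref{rmk:fibres}. By that remark and
Lemma~\ref{lem:fano}, the fibre of $V\cap T\to U$ over a general point of
any component of $U$ is non-empty and irreducible. It is a point or has
Kodaira dimension $-\infty$. In particular, the open subset of $\cV_{[r]}$
on which the restrictions to the fibre are general is non-empty. By
Remark~\ref{rmk:general}, the component $X$ meets this open subset. A
dimension count then shows that $X$ dominates a component $U_0$ of $U$,
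and that its general fibre is the one just described.

If this fibre had Kodaira dimension $-\infty$, the easy addition formula
would give $\kappa(X)=-\infty$. So the fibre is a point. It follows that
$r-|J|=\dim T''\geq1$ and that $X$ is birational to $U_0$. Now $U_0$ is a
component of the zero set of $|J|<r$ general polynomials in the torus $T'$
of dimension $n+|J|$. The induction hypothesis completes the proof.
\end{proof}

\end{document}
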